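\documentclass[12pt]{article}
\usepackage{fullpage, amsmath, amsthm, amssymb}

\DeclareMathOperator{\cc}{cc}
\DeclareMathOperator{\Ex}{\mathbb{E}}
\newcommand{\IND}{\mathrm{IND}}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Lifting with a Fixed Gadget:\\ Direct Sums and Multitask Efficiencies in the Communication Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A lifting theorem says that the best protocol for a composed problem $g\circ f$ is essentially to follow a decision tree for $g$. The standard theorems for deterministic communication need the inner function $f$ to grow with the number of variables of $g$. We prove a lifting theorem in which $f$ is a \textit{fixed} index function and the leading constant is arbitrarily close to 1. It applies to decision trees that may, at an arbitrarily high fixed price, choose the value of a variable instead of querying it.

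It follows that lifted problems satisfy a near-perfect Direct Sum theorem and XOR lemma: $t$ instances cost at least $(1-\delta)t$ times as much as one, for every $t$. The corresponding Direct Sum statement is false for general functions. We also prove Drucker's Query-Model Embedding Conjecture, for both the index function and random inner functions, and show that the communication model is universal for economic cost functions even when costs are amortized. The main proof runs exponentially many simulations at once and keeps their states linearly independent.
\end{abstract}

\section{Introduction}

Suppose Alice holds $x_1,\ldots,x_k$, Bob holds $y_1,\ldots,y_k$, and they want to compute
\[(g\circ f)(x,y)=g(f(x_1,y_1),\ldots,f(x_k,y_k)).\]
They can follow an optimal decision tree for $g$ and run a protocol for $f$ at each query. Writing $\cc$ for deterministic communication complexity and $D$ for decision tree depth, this gives $\cc(g\circ f)\le\cc(f)D(g)$. In his study of `multitask efficiencies', Drucker \cite{Dru} conjectured that for a suitable inner function, or `gadget', almost nothing better is possible. His Query-Model Embedding Conjecture states that for every $k$ and $\delta\in(0,1)$ there is an $f$ with $\cc(f)>0$ such that
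\begin{equation}\label{conj}
\cc(g\circ f)\ge(1-\delta)\cc(f)D(g)\qquad\text{for all }g:\{0,1\}^k\to\mathbb N.
\end{equation}

Bounds of this kind, with an unspecified constant in place of $1-\delta$, are called lifting theorems. Raz and McKenzie \cite{RM} proved one for the index function
\[\IND_m:[m]\times\{0,1\}^m\to\{0,1\},\qquad \IND_m(x,y)=y_x,\]
with $m$ polynomial in $k$; see also \cite{GPW18}, and \cite{CKLM}, \cite{CFKMP} for other gadgets. Lovett, Meka, Mertz, Pitassi and Zhang \cite{LMMPZ} made $m$ nearly linear in $k$, and gave a variant in which $m$ scales polynomially with $D(g)$. Lifting with a gadget of constant size is a central goal of the area; see \cite{BK}.

The growth of the gadget matters for the Direct Sum problem \cite{KRW}, which asks whether $t$ instances of a problem $F$ cost about $t\cdot\cc(F)$. For a fixed $F=g\circ\IND_m$, these lifting theorems stop applying once $t$ is large. The general lower bounds for functions are of order $t\sqrt{\cc(F)}$, both for $t$ instances \cite{FKNN} and for their XOR \cite{IR}, \cite{Iye}. They rest on rank and cover number, whose logarithms can be much smaller than $\cc(F)$ for lifted functions \cite{GPW18}. Moreover, savings do occur: Mackenzie and Saffidine \cite{MS} found total functions for which a joint protocol saves a constant fraction of the cost.

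\subsection{Our Results}

Consider a query algorithm playing against an adversary. As usual, it may \textit{query} an unassigned variable at cost 1, and the adversary chooses the value. We also let it \textit{dictate} an unassigned variable at cost $K\ge1$, choosing the value itself. Let $D_K(g)$ be the least cost at which it can be sure of reaching a certificate for $g$. Then $D_K(g)\le D(g)$, with equality if $K\ge D(g)$.

We allow $g$ to be any search problem. Let $L(F)$ be the least number of leaves of a protocol for $F$, so that $\cc(F)\ge\log L(F)$. Logarithms are to base 2.

\begin{theorem}\label{main}
Let $m=2^b$ with $b\ge3$, and let $K\ge1$. For every $k$ and every search problem $g$ on $k$ bits,
\[\log L(g\circ\IND_m)\ \ge\ (b-\log K-2\log b-6)\,D_K(g)\ -\ k\cdot me^{-m/32}.\]
\end{theorem}

No relation between $m$ and $k$ is assumed. Since $\cc(\IND_m)\le b+1$, the coefficient of $D_K(g)$ is optimal up to lower-order terms when $\log K=o(b)$. The additive loss per variable is doubly exponentially small in $b$.

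Dictation is useless on a collection of independent problems of depth at most $K$, however many there are. This gives the following Direct Sum theorem and XOR lemma.

\begin{theorem}\label{dsum}
Let $d,k\ge1$ and $\delta\in(0,1)$. Suppose $m=2^b$ satisfies
\[\delta(b+1)\ge\log d+2\log b+8\qquad\text{and}\qquad m\ge64\ln(24k).\]
For any $t\ge1$, let $g_1,\ldots,g_t$ be search problems on at most $k$ bits each, with $1\le D(g_j)\le d$, and let $F_j=g_j\circ\IND_m$. Then solving $F_1,\ldots,F_t$ on independent inputs requires at least
\[(1-\delta)(b+1)\sum_j D(g_j)\ \ge\ (1-\delta)\sum_j\cc(F_j)\]
bits of communication. If the $g_j$ are total Boolean functions, the same bound holds for computing $F_1\oplus\cdots\oplus F_t$.
\end{theorem}

The case $t=1$, $d=k$ proves the Query-Model Embedding Conjecture. (Pad Alice's input if the two inputs to $f$ are required to have equal length.)

The conjecture was posed in order to classify the joint costs of functions on a common input. A function $C:\{0,1\}^l\to\mathbb Z_{\ge0}$ is an \textit{economic cost function} if it is monotone, vanishes exactly at $\mathbf 0$, and satisfies $C(Z\vee Z')\le C(Z)+C(Z')$. The costs of the subcollections of any $l$ nonconstant functions have these properties. Drucker proved that, up to scaling and small error, decision trees obey no other constraint. We obtain the same conclusion for communication, and it survives any amount of amortization.

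\begin{corollary}\label{univ}
For every economic cost function $C$ on $\{0,1\}^l$ and every $\epsilon\in(0,1)$, there are $T>0$ and total Boolean functions $F_1(x,y),\ldots,F_l(x,y)$ with the following property. For all $Z$ and all $t\ge1$, the communication complexity of computing $\{F_i:Z_i=1\}$ on each of $t$ independent inputs lies between $(1-\epsilon)tT\,C(Z)$ and $(1+\epsilon)tT\,C(Z)$.
\end{corollary}

The method also lifts ordinary depth with a gadget whose size is linear in the depth.

\begin{corollary}\label{linear}
Let $g$ be a search problem on $k$ bits. If $8$ divides $m$, $m\ge16(D(g)+3)$ and $m>32\ln(2k)$, then $\cc(g\circ\IND_m)\ge(D(g)-1)/2$.
\end{corollary}

Drucker suggested that a random inner function should satisfy (\ref{conj}). We confirm this by a separate argument, closer to earlier simulations. For $f:\{0,1\}^n\times\{0,1\}^n\to\{0,1\}$, let $M_f$ be the matrix with entries $(-1)^{f(x,y)}$. Put $\lambda(f)=2\log(2^n/\|M_f\|)$, where $\|\cdot\|$ is the spectral norm.

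\begin{theorem}\label{random}
For every $k$ there is a constant $C_k$ such that, for all $n\ge2$, all $f$ as above, and all search problems $g$ on $k$ bits,
\[\cc(g\circ f)\ge\big(\lambda(f)-C_k\sqrt n\log n\big)D(g).\]
\end{theorem}

A random $N\times N$ sign matrix has norm $O(\sqrt N)$ with probability $1-o(1)$ (see \cite{Ver}, Section 4.4). Thus almost every $f$ has $\lambda(f)\ge n-O(1)$, and inner product modulo 2 has $\lambda(f)=n$. Since $\cc(f)\le n+1$, all these functions satisfy (\ref{conj}) for large $n$.

We do not prove that $\cc(g\circ f)=\Omega(D(g))$ for one fixed $f$ and \textit{all} $g$. Theorem \ref{main} falls short of this because of its additive term, and because $D_K(g)$ can be far below $D(g)$. For example, one dictation certifies the OR function.

\subsection{Outline and Methods}

Like earlier lifting proofs, ours walks down a protocol tree while playing against a query adversary. Bob's input has $N=km$ bits, which we call \textit{positions}, and Alice's input points to one position in each of $k$ blocks. We keep Alice's set of inputs `spread', so that no pointer is predictable. When some pointers become predictable, we fix them and query their blocks. This part is the blockwise-density method of \cite{GLMWZ}, \cite{GPW20}.

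The difficulty is to ensure that Bob's bits at those positions can still take the values the adversary demands. Beame and Koroth \cite{BK} achieved this with a constant-size gadget when Bob sends only parities; see also \cite{CMSS}. Each parity makes one position dependent on the others, and Alice is steered away from that position. We obtain the same rate, about one lost position per bit, for \textit{arbitrary} messages.

To do so we run many simulations, called `threads', down the same path of the protocol. Each thread has its own set $E$ of available positions, initially of size $N/4$, and plays its own game against the adversary. Its state is recorded by the polynomial
\[[\,y\text{ agrees with the values fixed so far}\,]\cdot\prod_{p\in E}y_p.\]
Our invariant is that these polynomials are linearly independent on Bob's current set. Three facts make it useful:
\begin{itemize}
\item[(i)] When Bob speaks, the threads can be divided between his two messages so that both parts stay independent.
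\item[(ii)] If a thread cannot shrink $E$ without losing independence, then it can accept any answers on positions of $E$.
\item[(iii)] There are few independent polynomials of degree much below $N/4$. Hence some surviving thread has shrunk $E$ only a little.
\end{itemize}
The link between independent monomials and shattered sets is familiar from linear-algebraic proofs of the Sauer--Shelah lemma \cite{FP}, \cite{Smo}. The new ingredient is to maintain independence across threads that have received different answers.

When a thread gives up many positions at once, Alice may be unable to avoid all of them. We dictate the blocks in which she hits one. Since her set is spread, such blocks are rare enough to pay for at price $K$.

\section{Definitions and Preliminary Results}

\subsection{Search Problems and Protocols}

A \textit{search problem} $g$ on $k$ bits assigns to each $z\in\{0,1\}^k$ a nonempty set of correct outputs. This includes total and partial functions. A partial assignment $\rho$ \textit{certifies} $g$ if some output is correct for every $z$ extending $\rho$.

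A \textit{protocol} is a binary tree. At each internal node, one player chooses a child as a function of his or her input. Each leaf is labeled with an output, which must be correct for all inputs reaching it. The inputs reaching a node $v$ form a rectangle $X_v\times Y_v$. For total functions, this output convention is equivalent to requiring that both players learn the value.

\subsection{Dictation}

Define $V(\rho)=0$ if $\rho$ certifies $g$. Otherwise, define
\[V(\rho)=\min_{i\text{ unassigned}}\ \min\Big\{1+\max_{\beta\in\{0,1\}}V(\rho,z_i=\beta),\ \ K+\min_{\beta\in\{0,1\}}V(\rho,z_i=\beta)\Big\}.\]
Then $D_K(g)=V(\emptyset)$. The \textit{optimal adversary} answers each query so as to maximize $V$. Against it, a query lowers $V$ by at most 1 and a dictation lowers $V$ by at most $K$. So every play against it that reaches a certificate satisfies
\begin{equation}\label{adv}
(\text{number of queries})+K\cdot(\text{number of dictations})\ \ge\ D_K(g).
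\end{equation}

The next claim extends the Direct Sum theorem for decision trees (see \cite{JKS}).

\begin{claim}\label{additive}
Let $g_1,\ldots,g_t$ have disjoint variables, with $D(g_j)\le K$ for all $j$. Let $g$ be the problem of solving all of them or, for total Boolean functions, of computing their XOR. Then $D_K(g)=\sum_jD(g_j)$.
\end{claim}

\begin{proof}
The upper bound is clear. For the lower bound, the adversary answers each query to $g_j$ so as to maximize the depth of the restricted problem. That depth then falls by at most 1. In both cases a certificate for $g$ must certify every $g_j$. If no variable of $g_j$ was dictated, at least $D(g_j)$ of them were queried. Otherwise at least $K\ge D(g_j)$ was spent on $g_j$.
\end{proof}

\subsection{Spread Sets}\label{spreadsec}

A \textit{position} is a pair $(i,j)\in[k]\times[m]$, and its \textit{block} is $i$. For $U\subseteq[k]$, we identify $x\in[m]^U$ with the set of positions $\{(i,x_i):i\in U\}$.

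Fix $1\le\kappa\le s$, and sets $A_i\subseteq[m]$ of size $s$ for $i\in U$. The \textit{deficiency} of a nonempty set $X\subseteq\prod_{i\in U}A_i$ is
\[\Phi(X)=|U|\log s-\log|X|\ \ge\ 0.\]
Say that $X$ is \textit{spread} if $\Pr_{x\in X}[x_I=\alpha]\le\kappa^{-|I|}$ for all $I\subseteq U$ and all $\alpha$. All probabilities over sets are uniform. Our first claim is standard \cite{GLMWZ}, \cite{GPW20}.

\begin{claim}\label{restore}
For every nonempty $X$ there are $I\subseteq U$ and $\alpha$ such that the set $X'=\{x_{U\setminus I}:x\in X,\ x_I=\alpha\}$ is nonempty and spread, and
\[\Phi(X')\le\Phi(X)-|I|\log(s/\kappa).\]
\end{claim}

\begin{proof}
Take a maximal $I$, possibly empty, for which some $\alpha$ has $\Pr[x_I=\alpha]\ge\kappa^{-|I|}$. This gives the bound on $\Phi(X')$. If $X'$ violated spreadness on a set $J$, then $I\cup J$ would contradict maximality.
\end{proof}

The second claim says that a spread set can mostly avoid any given set of positions.

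\begin{claim}\label{avoid}
Let $X$ be spread, let $\Delta$ be a set of positions, and let $\Lambda\ge0$. There is a set $H\subseteq\Delta$, with set of blocks $J$, such that $X_H=\{x_{U\setminus J}:x\in X,\ x\cap\Delta=H\}$ is nonempty and
\[\Phi(X_H)\le\Phi(X)-\Lambda|H|+\frac{\Lambda+2}{\kappa}|\Delta|.\]
\end{claim}

\begin{proof}
Let $H=x\cap\Delta$ for a random $x\in X$, and let $\pi$ be the distribution of $H$. Spreadness gives $\Ex|H|\le|\Delta|/\kappa$. Compare $\pi$ with the probability distribution
\[\pi'(H)=\kappa^{-|H|}(1+1/\kappa)^{-|\Delta|}\]
on subsets of $\Delta$. Since relative entropy is nonnegative,
\[\Ex\log\frac1{\pi(H)}\le\Ex\log\frac1{\pi'(H)}\le\Ex|H|\cdot\log s+\frac{2|\Delta|}{\kappa}.\]
The positions of $H$ lie in distinct blocks, so $\Phi(X_H)=\Phi(X)+\log(1/\pi(H))-|H|\log s$. Therefore
\[\Ex\big[\Phi(X_H)+\Lambda|H|\big]\le\Phi(X)+(\Lambda+2)|\Delta|/\kappa.\]
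Some $H$ in the support of $\pi$ does at least as well as the average.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{First Steps}

We will prove the following more flexible statement.

\begin{lemma}\label{sim}
Let $a>0$, $K\ge1$ and $\eta\in(0,1]$. Let $m$ be a multiple of $8$ with
\[m\ge8\cdot2^a(aK+3)/\eta.\]
If $g$ is a search problem on $k$ bits and $g\circ\IND_m$ has a protocol with $L$ leaves, then
\[aD_K(g)\le(1+\eta)\log L+\eta+(aK+1)\lfloor2ke^{-m/32}\rfloor.\]
\end{lemma}

First we derive the results on the index function from it.

\begin{proof}[Proof of Theorem \ref{main}]
Put $a=b-\log K-2\log b-4$ and $\eta=1/b$. We may assume $a>2$ and $D_K(g)\ge1$, since otherwise the claimed bound is not positive. We have
\[8\cdot2^a(aK+3)/\eta=m\cdot\frac{aK+3}{2Kb}\le m,\]
so Lemma \ref{sim} applies, and also $aK+1\le m/8$. Since $a/(1+\eta)\ge a-1$, we get
\[\log L\ge(a-1)D_K(g)-1-kme^{-m/32}\ge(a-2)D_K(g)-kme^{-m/32}.\qedhere\]
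\end{proof}

\begin{proof}[Proof of Theorem \ref{dsum}]
Apply Theorem \ref{main} with $K=d$ to the combined problem, which has at most $tk$ variables. By Claim \ref{additive}, its value of $D_K$ is $\sum_jD(g_j)\ge t$. Since $me^{-m/64}\le64/e<24$, the additive term is at most $24tke^{-m/64}\le t$. So the communication is at least
\[(b-\log d-2\log b-7)\sum_jD(g_j)\ge(1-\delta)(b+1)\sum_jD(g_j).\]
Finally, $\cc(F_j)\le(b+1)D(g_j)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{univ}]
Let $\delta=\epsilon/2$. Theorem 1 of \cite{Dru} gives $T_0>0$ and total Boolean functions $g_1,\ldots,g_l$ on a common $k$-bit input, such that each tuple $g_Z=(g_i:Z_i=1)$ satisfies
\[(1-\delta)T_0\,C(Z)\le D(g_Z)\le(1+\delta)T_0\,C(Z).\]
Choose $m=2^b$ as in Theorem \ref{dsum} with $d=k$, and let $F_i=g_i\circ\IND_m$. Then $t$ instances of $g_Z\circ\IND_m$ cost between $(1-\delta)t(b+1)D(g_Z)$ and $t(b+1)D(g_Z)$ bits. Take $T=(b+1)T_0$.
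\end{proof}

\begin{proof}[Proof of Corollary \ref{linear}]
We may assume $D(g)\ge1$. Apply Lemma \ref{sim} with $a=\eta=1$ and $K=D(g)$. The last term vanishes, and $D_K(g)=D(g)$ by Claim \ref{additive}.
\end{proof}

\subsection{States and Threads}

View Bob's input as an assignment $y$ to the $N=km$ positions. A \textit{state} is a pair $(\sigma,E)$, where $\sigma$ is a partial assignment to positions and $E$ is a set of positions not assigned by $\sigma$. Its polynomial is
\[u_{\sigma,E}(y)=\prod_{p:\,\sigma(p)=1}y_p\ \prod_{p:\,\sigma(p)=0}(1-y_p)\ \prod_{p\in E}y_p.\]
This is multilinear of degree $|\sigma|+|E|$, and it vanishes on every Boolean $y$ that does not extend $\sigma$.

A list of states is \textit{independent on} $Y\subseteq\{0,1\}^N$ if its polynomials are linearly independent as real functions on $Y$. A state $(\sigma,E)$ in such a list is \textit{tight} if, for every $E'\subsetneq E$, the function $u_{\sigma,E'}$ on $Y$ lies in the span of the polynomials of the other states. Note that changing one state may destroy the tightness of another.

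\begin{lemma}\label{alg}
Consider a list of states that is independent on $Y$, and a state $(\sigma,E)$ in it.
\begin{itemize}
\item[(i)] There is $E'\subseteq E$ such that, after replacing $(\sigma,E)$ by $(\sigma,E')$, the list is independent and the new state is tight.
\item[(ii)] If $(\sigma,E)$ is tight, then for every $P\subseteq E$ and \emph{every} $w\in\{0,1\}^P$, replacing it by $(\sigma\cup w,E\setminus P)$ preserves independence.
\item[(iii)] If $P$ is disjoint from $E$ and from the domain of $\sigma$, then for \emph{some} $w\in\{0,1\}^P$, replacing $(\sigma,E)$ by $(\sigma\cup w,E)$ preserves independence.
\item[(iv)] If $Y$ is partitioned into $Y_0$ and $Y_1$, the list can be partitioned into a list independent on $Y_0$ and a list independent on $Y_1$.
\end{itemize}
\end{lemma}

Now fix the protocol and the parameters of Lemma \ref{sim}, and put
\[s=m/8,\qquad\kappa=s/2^a,\qquad\Lambda=aK+1.\]
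Then $1\le\kappa\le s$, $\log(s/\kappa)=a$, and $(\Lambda+2)/\kappa\le\eta$.

A \textit{thread} consists of the following data:
\begin{itemize}
\item a partial assignment $\rho$ to $z\in\{0,1\}^k$, reached by a play against the optimal adversary, with set of unassigned blocks $U$;
\item a pointer $\xi_i\in[m]$ for each $i\notin U$;
\item a state $(\sigma,E)$, where $\sigma$ assigns $\rho_i$ to $(i,\xi_i)$ for each $i\notin U$, and assigns nothing else;
\item a nonempty set $X\subseteq\prod_{i\in U}A_i$, where the sets $A_i$ have size $s$ and are chosen when the thread is created.
\end{itemize}
The thread is \textit{valid at} a node $v$ of the protocol if
\begin{itemize}
\item[(1)] $(\xi,x)\in X_v$ for every $x\in X$;
\item[(2)] $x\subseteq E$ for every $x\in X$;
\item[(3)] $X$ is spread.
\end{itemize}
An \textit{ensemble at} $v$ is a list of threads valid at $v$ whose states are independent on $Y_v$.

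\subsection{Application of Ensembles}

We now prove Lemma \ref{sim}, assuming Lemma \ref{alg}. We build an ensemble at the root, carry it to a leaf, and then select one thread. We always modify one thread at a time, holding the others fixed.

\paragraph{The root.}
For a set $E$ of $N/4$ positions, call a block \textit{poor} if it contains fewer than $s=m/8$ positions of $E$. For a random $E$, Hoeffding's inequality for sampling without replacement \cite{Hoe} shows that each block is poor with probability at most $e^{-2m(1/8)^2}=e^{-m/32}$. By Markov's inequality, at least half of the sets $E$ have at most
\[r=\lfloor2ke^{-m/32}\rfloor\]
poor blocks. Create one thread for each such $E$, with state $(\emptyset,E)$. These polynomials are distinct monomials, so they are independent on $\{0,1\}^N$.

For each thread in turn, choose a position $(i,\xi_i)\notin E$ in every poor block $i$. Assign values to these positions by Lemma \ref{alg}(iii), and dictate the same values to the corresponding variables $z_i$. In every other block, let $A_i$ consist of $s$ pointers to positions of $E$. Let $X=\prod_{i\in U}A_i$.

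This gives an ensemble at the root with at least $\frac12\binom N{N/4}$ threads. Each has $\Phi(X)=0$, has made at most $r$ dictations, and has a polynomial of degree at most $N/4+r$.

\paragraph{Two operations.}
The first operation restores spreadness. It requires a tight state, and that every $x\in X$ be contained in $E$.
\begin{itemize}
\item[]\textbf{Repair:} Apply Claim \ref{restore} to obtain $I$, $\alpha$ and $X'$. Set $\xi_I=\alpha$ and replace $X$ by $X'$. Query the variables $z_i$, $i\in I$. Remove the positions of $\alpha$ from $E$, and let $\sigma$ assign the adversary's answers to them.
\end{itemize}
By Lemma \ref{alg}(ii), independence is preserved whatever the answers are. The degree of the polynomial is unchanged, and $\Phi$ falls by at least $a$ per query. The new set $X$ is spread, and its members are still contained in $E$.

The second operation makes a valid thread tight.
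\begin{itemize}
\item[]\textbf{Settle:} While the state $(\sigma,E)$ is not tight, do the following.
\begin{itemize}
\item[(a)] Replace $E$ by the set $E'$ of Lemma \ref{alg}(i). We say that the positions in $\Delta=E\setminus E'$ are \textit{dropped}.
\item[(b)] Apply Claim \ref{avoid} to $X$ and $\Delta$, obtaining $H$ with set of blocks $J$. Fix the pointers $\xi_J$ according to $H$, and replace $X$ by $X_H$.
\item[(c)] Run Repair on this new set $X$, whose blocks exclude $J$.
\item[(d)] Extend $\sigma$ to $H$ by Lemma \ref{alg}(iii), and dictate the same values to the variables $z_i$, $i\in J$.
\end{itemize}
\end{itemize}
Each step is legitimate. In (b), $X$ is spread because the thread was valid. In (c), the state is tight by (a), and the members of $X_H$ avoid $\Delta$, so they are contained in $E'$. In (d), the positions of $H\subseteq\Delta$ are unassigned and lie outside $E'$. The order of (c) and (d) matters, since (d) may destroy tightness.

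After (d), the thread is valid at the same node and the list is independent. Each iteration drops at least one position, so Settle terminates. An iteration that makes $q$ queries changes the degree by $|H|-|\Delta|$, and changes $\Phi$ by at most
\begin{equation}\label{step}
\eta|\Delta|-\Lambda|H|-aq.
\end{equation}

\paragraph{Walking down the protocol.}
Suppose we have an ensemble of $M$ threads at a node $v$ with children $v_0,v_1$. Let $\omega_\beta$ be the fraction of the leaves below $v$ that lie below $v_\beta$. Thus $\omega_0+\omega_1=1$.

If Bob speaks at $v$, Lemma \ref{alg}(iv) divides the threads into an ensemble at $v_0$ and an ensemble at $v_1$. For some $\beta$, the ensemble at $v_\beta$ has at least $\omega_\beta M$ threads, and we move there.

If Alice speaks at $v$, treat each thread in turn as follows. Run Settle. Choose $\beta$ such that at least an $\omega_\beta$ fraction of the inputs $(\xi,x)$, $x\in X$, go to $v_\beta$, and restrict $X$ to these. This raises $\Phi$ by at most $\log(1/\omega_\beta)$. No state has changed since Settle ended, so this thread's state is still tight. Run Repair, making the thread valid at $v_\beta$.

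Once all threads have been treated, their states are independent on $Y_v=Y_{v_0}=Y_{v_1}$. Some $\beta$ was chosen by at least $\omega_\beta M$ of them. Keep these threads and move to $v_\beta$.

Along the resulting path, the numbers $\omega_\beta$ multiply to $1/L$. So we reach a leaf $v$ with at least $\frac1{2L}\binom N{N/4}$ threads. In each of them, Alice's messages have raised $\Phi$ by at most $\log L$ in total.

\paragraph{The leaf.}
Run Settle on each thread in turn. We claim that when this ends for a given thread, its assignment $\rho$ certifies $g$.

Let $z$ extend $\rho$, and take any $x\in X$. Let $w$ assign $z_i$ to $(i,x_i)$ for each $i\in U$. These positions lie in $E$ and the state is tight. By Lemma \ref{alg}(ii), the polynomial $u_{\sigma\cup w,E\setminus x}$ is therefore nonzero on $Y_v$. So some $y\in Y_v$ extends $\sigma\cup w$. The input $((\xi,x),y)$ reaches $v$, and its $k$ gadget values are $z$. Hence the label of $v$ is correct for $z$, proving the claim. Settling later threads does not change $\rho$.

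\paragraph{Selecting a thread.}
The final states are still independent. Choose a thread whose polynomial has the largest degree, and write that degree as $N/4-h$. We claim that
\begin{equation}\label{degree}
h\le1+\log L.
\end{equation}
We may assume $h\ge0$. For $1\le j\le N/4$ we have $\binom N{j-1}\le\frac13\binom Nj$. Counting dimensions,
\[\frac1{2L}\binom N{N/4}\ \le\ \sum_{j\le N/4-h}\binom Nj\ \le\ \frac32\cdot3^{-h}\binom N{N/4}.\]
Thus $3^h\le3L$, which gives (\ref{degree}).

Suppose the chosen thread made $n_{\rm query}$ queries, dropped $n_{\rm drop}$ positions, and made $n_{\rm dict}$ dictations during calls to Settle. Its final degree is at most $N/4+r+n_{\rm dict}-n_{\rm drop}$. By (\ref{degree}),
\[n_{\rm drop}\le1+\log L+r+n_{\rm dict}.\]
Its deficiency started at zero and is nonnegative at the end. Adding up (\ref{step}), the effects of the other calls to Repair, and the effects of Alice's messages, we obtain
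\[0\le\log L+\eta\,n_{\rm drop}-\Lambda\,n_{\rm dict}-a\,n_{\rm query}.\]
Combining these inequalities and using $\Lambda-\eta\ge aK$ gives
\[a\,(n_{\rm query}+Kn_{\rm dict})\le(1+\eta)\log L+\eta+r.\]
Finally, the thread reached a certificate, so (\ref{adv}) gives $D_K(g)\le n_{\rm query}+K(n_{\rm dict}+r)$. Hence
\[aD_K(g)\le(1+\eta)\log L+\eta+(aK+1)r.\]
This proves Lemma \ref{sim}, assuming Lemma \ref{alg}. \qed

\subsection{Maintaining Independence}

It remains to prove Lemma \ref{alg}. Regard all polynomials as functions on $Y$, and let $W$ be the span of the polynomials of the states other than $(\sigma,E)$. A replacement preserves independence exactly when the new polynomial lies outside $W$. By assumption, $u_{\sigma,E}\notin W$.

For (i), take an inclusion-minimal $E'\subseteq E$ with $u_{\sigma,E'}\notin W$.

For (ii), let $P_0=\{p\in P:w_p=0\}$. Expanding the factors $1-y_p$ for $p\in P_0$ gives
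\[u_{\sigma\cup w,\,E\setminus P}=\sum_{Q\subseteq P_0}(-1)^{|P_0\setminus Q|}\,u_{\sigma,\,E\setminus Q}.\]
By tightness, every term with $Q\ne\emptyset$ lies in $W$. The remaining term does not, so the sum does not.

For (iii), we have $u_{\sigma,E}=\sum_{w\in\{0,1\}^P}u_{\sigma\cup w,E}$. Some summand must lie outside $W$.

For (iv), suppose the list has $M$ states. Form the matrix whose rows are their polynomials and whose columns are indexed by $Y$. It has rank $M$, so some $M$ columns form an invertible submatrix. Let $B_0\subseteq Y_0$ and $B_1\subseteq Y_1$ be these columns. The Laplace expansion of the determinant along $B_0$ has a nonzero term. This term partitions the rows into sets $R_0,R_1$ such that the square submatrices $R_0\times B_0$ and $R_1\times B_1$ are both invertible. The states in $R_\beta$ are then independent on $Y_\beta$. \qed

\section{Proof of Theorem \ref{random}}

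Here $k$ is fixed, and one simulation suffices. To obtain the full constant $\lambda=\lambda(f)$, we control the \textit{sum} of the two players' deficiencies on each set of blocks.

\subsection{Flat Sets}

Let $\Sigma=\{0,1\}^n$, $R=(kn+1)^{2^k}$, and $\gamma=\log(2^{k+2}R)=O_k(\log n)$. For $I\subseteq U\subseteq[k]$, an \textit{$I$-fiber} of $X\subseteq\Sigma^U$ is a nonempty set of the form $\{x\in X:x_I=\alpha\}$. Call $X$ \textit{flat} if, for every $I$, the sizes of its $I$-fibers differ by a factor of at most $2^\gamma$. The following is a standard pigeonhole argument.

\begin{claim}\label{flat}
Every nonempty $X\subseteq\Sigma^U$ has a flat subset of size at least $2^{-\gamma}|X|$.
\end{claim}

\begin{proof}
Label $x\in X$ by the vector $(\ell_I)_{I\subseteq U}$ of integers such that its $I$-fiber has size in $[2^{\ell_I},2^{\ell_I+1})$. Keep the elements with the most common label $(\ell_I)$. There are at least $|X|/R$ of them, and they lie in at most $|X|/2^{\ell_I}$ different $I$-fibers.

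Now repeatedly delete any $I$-fiber with fewer than $2^{\ell_I}/(2^{k+1}R)$ remaining elements. Over all $I$, this deletes at most $|X|/(2R)$ elements. Every surviving $I$-fiber has size between $2^{\ell_I}/(2^{k+1}R)$ and $2^{\ell_I+1}$.
\end{proof}

For nonempty $X,Y\subseteq\Sigma^U$ and $I\subseteq U$, define
\[\psi(I)=2n|I|+\log\max_\alpha\Pr_{x\in X}[x_I=\alpha]+\log\max_{\alpha'}\Pr_{y\in Y}[y_I=\alpha']\ \ge\ 0.\]

\begin{claim}\label{hit}
If $\psi(J)\le\lambda|J|-2k$ for all nonempty $J\subseteq U$, then $(f(x_i,y_i))_{i\in U}$ takes every value in $\{0,1\}^U$ on $X\times Y$.
\end{claim}

\begin{proof}
Let $p,p'$ be the distributions of $x_J,y_J$. The parity of the gadget values on $J$ has bias
\[|p^{\top}M_f^{\otimes|J|}p'|\le\|p\|_2\|p'\|_2\|M_f\|^{|J|}\le2^{(\psi(J)-\lambda|J|)/2}\le2^{-k},\]
where we used $\|p\|_2^2\le\|p\|_\infty$. There are fewer than $2^k$ nonempty sets $J$. By Fourier inversion, every value has positive probability.
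\end{proof}

\subsection{The Simulation}

Fix a protocol for $g\circ f$ of cost $c=\cc(g\circ f)\le k(n+1)$. Put
\[\tau=\lceil\sqrt n\rceil,\qquad B=\tau+(4k+2)\gamma,\qquad\mu=\lambda-B-2k.\]
We may assume $D(g)\ge1$ and $\mu>4\gamma$, since otherwise the theorem is trivial for large enough $C_k$.

We play against an adversary that forces $D(g)$ queries. On each queried block, both inputs are fixed so that $f$ equals the adversary's answer. On the set $U$ of unqueried blocks we keep sets $X,Y\subseteq\Sigma^U$, all of whose pairs reach the current node. Initially $X=Y=\Sigma^k$. Define the \textit{excess} as $\max_{I\subseteq U}(\psi(I)-\mu|I|)$; it is initially zero. Until a leaf is reached, we repeat the following round.

\begin{itemize}
\item[]\textbf{Phase 1:} Follow the protocol for $\tau$ steps, or until a leaf, always keeping the larger part of the speaker's set. Then flatten $X$ and $Y$ by Claim \ref{flat}.
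\item[]\textbf{Phase 2:} While some nonempty $I$ has $\psi(I)\ge\mu|I|$, query $z_I$. Choose $I$-fibers of $X$ and $Y$ whose gadget values equal the answers. Restrict to these fibers, remove $I$ from $U$, and flatten both sets again.
\end{itemize}

Each round ends with excess zero. Phase 1 raises every $\psi(I)$ by at most the number of steps taken plus $2\gamma$. For an iteration of Phase 2, flatness shows that the new function $\psi'$ satisfies
\begin{equation}\label{fiber}
\psi'(J)\le\psi(I\cup J)-\psi(I)+4\gamma\le\psi(I\cup J)-\mu|I|+4\gamma
\end{equation}
for all $J\subseteq U\setminus I$. Here $2\gamma$ accounts for the choice of fibers and $2\gamma$ for flattening again. So the iteration raises the excess by at most $4\gamma$.

There are at most $k$ iterations, so the excess never exceeds $B$. Thus $\psi(J)\le\mu|J|+B\le\lambda|J|-2k$ for every nonempty $J$. Claim \ref{hit} now shows that the fibers needed in Phase 2 always exist. It also shows that the answers certify $g$ when the last round ends. Hence the total number $q$ of queries is at least $D(g)$.

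Finally, follow the quantity $\psi(U)$, which starts at zero and remains nonnegative. There are at most $c/\tau+1$ rounds. By (\ref{fiber}) with $J=U\setminus I$, Phase 2 lowers $\psi(U)$ by at least $\mu-4\gamma$ per query. Therefore
\[(\mu-4\gamma)\,q\le c+2\gamma(c/\tau+1)=c+O_k(\sqrt n\log n).\]
Since $\mu-4\gamma=\lambda-O_k(\sqrt n)$ and $q\ge D(g)\ge1$, the theorem follows. \qed

\end{document}
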